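\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\def\Z{\mathbb Z}
\def\cE{{\cal E}}
\def\cF{{\cal F}}
\def\cR{{\cal R}}
\def\cX{{\cal X}}
\def\cY{{\cal Y}}

\title{Decomposing complete graphs via row-sum matrices: the packing problem for irregular graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine which lists of graphs of bounded maximum degree decompose a large complete graph. The graphs may have arbitrary orders, degree sequences and structure. A decomposition exists exactly when their vertices can be arranged in a row-sum matrix that keeps a bounded number of explicitly described edges apart.

It follows that Wilson's divisibility conditions for decomposing $K_n$ into copies of $F$ suffice once $n\geq C|V(F)|$, and that every list with at most $\binom n2-Cn$ edges packs into $K_n$. Here $C$ depends only on the maximum degree.
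\end{abstract}

\section{Introduction}
We write $V(F)$ and $e(F)$ for the vertex set and the number of edges of a simple graph $F$, and we call a multiset a \emph{list}. A list $\cF=[F_1,\ldots,F_t]$ of graphs \emph{packs} into the complete graph $K_n$ if $K_n$ contains edge-disjoint copies of its members. It \emph{decomposes} $K_n$ if such copies can use every edge. Adding isolated vertices, we assume that each $F_i$ has $n$ vertices. Since single edges may be appended to $\cF$, every packing question is also a decomposition question.

The \emph{packing problem for graphs of bounded degree} asks which lists of graphs of maximum degree at most $\Delta$ decompose $K_n$, when $n$ is large in terms of $\Delta$. For copies of one fixed graph, the answer is classical.

\begin{theorem}[\cite{Wilson}]\label{wilson}
Let $n$ be sufficiently large in terms of $F$. Then $K_n$ decomposes into copies of $F$ if and only if $e(F)$ divides $\binom n2$ and the greatest common divisor of the degrees of $F$ divides $n-1$.
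\end{theorem}

When the graphs may grow with $n$, Kim, K\"uhn, Osthus and Tyomkyn solved the problem approximately.

\begin{theorem}[\cite{KKOT}]\label{kkot}
Let $n$ be sufficiently large in terms of $\Delta$ and $\varepsilon>0$. Every list of $n$-vertex graphs of maximum degree at most $\Delta$, with at most $(1-\varepsilon)\binom n2$ edges in all, packs into $K_n$.
\end{theorem}

The exact results in the literature need some structure in the graphs. The following theorem collects several of them.

\begin{theorem}[\cite{BHP,EJ,GJKKO,JKKO,KS}]
Let $n$ be sufficiently large in terms of $\Delta$ and $\varepsilon>0$. A list of graphs of order at most $n$ and maximum degree at most $\Delta$, with $\binom n2$ edges in all, decomposes $K_n$ in each of the following cases:
\begin{enumerate}
\item $n$ is odd and the graphs are cycles;
\item the graphs are trees of orders $1,2,\ldots,n$;
\item the graphs are spanning and $2$-regular;
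\item the graphs are spanning and regular, and at least $\varepsilon n$ of them have $\varepsilon n$ vertices in components of order at most $1/\varepsilon$.
\end{enumerate}
\end{theorem}

The closest exact results for irregular graphs are those of \cite{ABCHPT,ABCT}. They allow degenerate graphs of much larger maximum degree, but they need many members of the list to be non-spanning graphs with many leaves, or non-spanning trees.

We solve the problem with no structural assumption. Our criterion is stated in terms of matrices that resemble, and are named after, the row-sum matrices that Burgess, Danziger, Pastine and Traetta \cite{BDPT} formalized in their work on the Hamilton-Waterloo problem. There, each column is a permutation of a subset of a group, and the required row-sums are reached by rearranging a few entries within their columns. Here, each column has its own set of entries. A \emph{row-sum matrix for $\cF$} is an $n\times t$ matrix whose $i$-th column is a permutation of $V(F_i)$, and in which the degrees of the entries of each row add up to $n-1$. Two edges \emph{collide} if their ends occupy the same two rows. Thus a decomposition is a row-sum matrix with no collisions.

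The existence of a row-sum matrix is a stronger requirement than divisibility. For example, if $n$ is even and $F$ has exactly two vertices of odd degree, then a matrix for copies of $F$ needs at least $n/2$ columns, so $e(F)\leq n-1$. It is still not quite sufficient: if $n$ is odd and $\cF$ consists of cycles and two single edges, then these two edges collide in every row-sum matrix.

We show that obstructions of the second kind are confined to a bounded set of edges. Let $r_i$ be the most frequent degree in $F_i$ (the least one, in case of a tie). The \emph{deviation} of $x\in V(F_i)$ is $\deg(x)-r_i$, and the \emph{class} of $x$ is the set of vertices of $F_i$ with the same degree. Call $F_i$ \emph{$K$-special} if, for some $\delta\neq0$, it has exactly $s\geq1$ vertices of deviation $\delta$, and at most $K$ members of $\cF$ have $s$ or more such vertices. A vertex is \emph{$K$-rare} if it lies in a $K$-special graph and its class has size at most $K$. An edge is $K$-rare if both its ends are. There are at most $2\Delta K$ special graphs, and hence at most $2\Delta(\Delta+1)K^2$ rare vertices. Our main result is as follows.

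\begin{theorem}\label{main}
For every $\Delta$ there is a $K$ with the following property. For $n\geq K$, a list of $n$-vertex graphs of maximum degree at most $\Delta$ decomposes $K_n$ if and only if it has a row-sum matrix in which no two $K$-rare edges collide.
\end{theorem}

The proof gives no explicit value of $K$. For spanning regular graphs the condition is just the edge count, and the statement is the one conjectured in \cite{GJKKO}. Our subject is the irregular problem, in which the row-sums are a real constraint. For it we obtain the following consequences, which sharpen Theorems \ref{wilson} and \ref{kkot}.

\begin{cor}\label{consequences}
For every $\Delta$ there is a $C$ such that the following hold for graphs of maximum degree at most $\Delta$ with at least one edge.
\begin{enumerate}
\item Let $F$ have $n\geq C$ vertices, isolated vertices being allowed. Then $K_n$ decomposes into copies of $F$ if and only if $t=\binom n2/e(F)$ is an integer and the terms of $t$ copies of the degree sequence of $F$ can be split into $n$ lists of length $t$ and sum $n-1$.
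\item The conditions of Theorem \ref{wilson} are sufficient whenever $n\geq C|V(F)|$.
\item Every list of $n$-vertex graphs with at most $\binom n2-Cn$ edges in all packs into $K_n$.
\end{enumerate}
\end{cor}

A linear term is needed in the last part, as cycles leave at least $n/2$ edges uncovered when $n$ is even.

A \emph{$k$-sun} is a $k$-cycle with a pendant edge at each vertex. Liang and Guo \cite{LG} conjectured that $K_n$ decomposes into $k$-suns whenever $n\geq2k$ and $4k$ divides $n(n-1)$; see \cite{BPT} for the known cases, which include all odd primes $k$.

\begin{cor}\label{suns}
The conjecture of Liang and Guo holds for all but finitely many pairs $(k,n)$.
\end{cor}

Section \ref{sec:prelim} collects our tools. In Section \ref{sec:rsm} we rearrange a row-sum matrix within its columns so as to remove all collisions among vertices of infrequent deviation. In Section \ref{sec:switch} we build an absorber from matrices whose columns are permutations of a group and from matrices with zero row-sums. We need only cyclic groups. The plan of preparing one small absorber for all possible remainders of a reserved graph is that of Delcourt and Postle \cite{DP}. In Section \ref{sec:nibble} we adapt the approximate packing method of Ehard and Joos \cite{EJ}. Section \ref{sec:main} contains the proofs of Theorem \ref{main} and its corollaries.

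\section{Preliminary results}\label{sec:prelim}
We fix $\Delta$, and all asymptotic notation refers to $n\to\infty$. We take $V=\Z_n$ as the vertex set of $K_n$ and call its elements \emph{rows}. A \emph{placement} of a graph is an injective map from some of its vertices to $V$. It is \emph{complete} if all vertices are placed.

A graph on $V$ is \emph{$p$-typical} if any $j$ rows have $p^jn+O(n^{2/3})$ common neighbours, for all $j$ up to a sufficiently large constant depending on $\Delta$. We use the bounded differences inequality, both for independent variables and for random permutations \cite{McD}. It shows that the Cayley graph $\mathrm{cay}(\Z_n,S)$ is $p$-typical with high probability if $S$ contains each pair $\{s,-s\}$ with $2s\neq0$ independently with probability $p$. In the same way, randomly splitting the connection set of a typical Cayley graph gives typical Cayley graphs.

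\subsection{Matchings and embeddings}
We use two consequences of the max-flow min-cut theorem for a multigraph on $V$.
\begin{itemize}
\item[(F1)] Let $b:V\to\Z$ have sum zero. If at least $|\sum_{v\in U}b(v)|$ edges leave each set $U$, then some of the edges can be oriented so that in-degree minus out-degree equals $b$.
\item[(F2)] If there are $\ell n$ edges and each set $U$ spans at most $\ell|U|$ of them, then there is an orientation with all out-degrees $\ell$ \cite{Hakimi}.
\end{itemize}
We also use the Hajnal-Szemer\'edi theorem \cite{HS}: a graph of maximum degree less than $k$ has a proper $k$-colouring whose colour classes differ in size by at most one.

\begin{lemma}[\cite{Mont}]\label{template}
Let $Z$ be a non-empty set and $0\leq\ell\leq|Z|$. There is a bipartite graph with parts $A$ and $Y\cup Z$, with $O(|Z|)$ vertices and maximum degree at most $100$, which has a perfect matching between $A$ and $Y\cup Z'$ for every $\ell$-subset $Z'$ of $Z$.
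\end{lemma}

We call this graph a \emph{$(Z,\ell)$-template}. Montgomery constructs it with $|A|=3m$, $|Y|=|Z|=2m$ and $\ell=m$, for all large $m$. The general case follows by moving $m-\ell$ vertices from $Z$ to $Y$ and deleting the surplus vertices of $Z$.

Next is the blow-up lemma with image restrictions.

\begin{theorem}[\cite{KSS}]\label{blowup}
Given $D$ and $d,c>0$, there are $\varepsilon,\alpha>0$ such that the following holds for large $N$. Let $G$ have $D+1$ parts of size $N$, any two of which form an $\varepsilon$-regular pair of minimum degree at least $dN$. Let $B$ have maximum degree at most $D$ and $D+1$ independent parts of size $N$. Then $B$ embeds in $G$ part by part, even if up to $\alpha N$ vertices are each restricted to a given set of at least $cN$ vertices in the corresponding part of $G$.
\end{theorem}

\begin{theorem}[\cite{EGJ}]\label{egj}
Let $0<\beta<1$, $k\geq2$ and $\varepsilon=\beta/(50k^2)$, and let $N$ be large. Consider a $k$-uniform hypergraph with degrees at most $N$, codegrees at most $N^{1-\beta}$ and at most $\exp(N^{\varepsilon^2})$ edges. Given at most $\exp(N^{\varepsilon^2})$ sets $\cE$, each of at least $N^{1+\beta}$ edges, there is a matching $M$ with $|M\cap\cE|=(1\pm N^{-\varepsilon})|\cE|/N$ for all of them.
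\end{theorem}

\begin{cor}\label{fractional}
Fix $k$. Consider a hypergraph with $O(n^3)$ edges, each of size at most $k$. Let $f\geq0$ be a weighting of its edges with total at most $1$ at each vertex and at most $n^{-1/2}$ at each pair of vertices. Given polynomially many sets $\cE$ of edges, there is a matching $M$ with
\[|M\cap\cE|=f(\cE)+O\big(n^{-c}f(\cE)+n^{1/10}\big)\]
for all of them, where $c=c(k)>0$.
\end{cor}
\begin{proof}
Let $N=n^4$ and $\beta=1/40$. Replace each edge $e$ by $\lfloor Nf(e)\rfloor$ copies, each padded to size $k+1$ with vertices of its own. Add a set $\cE_0$ of $\lceil N^{1+\beta}\rceil$ disjoint new edges. Apply Theorem \ref{egj} to $\cE_0$ and to its union with the copies of each $\cE$, and subtract.
\end{proof}

\subsection{Exchanges within a column}
The following lemma is the exchange argument of Sauer and Spencer \cite{SS}.

\begin{lemma}\label{swap}
Let $\Phi$ be a graph on $V$. Let some $n$-vertex graphs have placements with no collisions, all unplaced vertices having degree at most $\Delta$. Suppose that, however the placements are completed, their union with $\Phi$ has maximum degree at most $d$. Suppose also that each graph has more than $(2\Delta+1)(d+1)$ unplaced vertices whose neighbours all have degree at most $\Delta$. Then the placements can be completed with no collisions and with no new edge in $\Phi$.
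\end{lemma}
\begin{proof}
Complete them so that as few new edges as possible collide or lie in $\Phi$, and let $\Psi$ be the union of $\Phi$ and all the graphs. Suppose that an offending edge remains, and let $x$ be a newly placed end of it. Choose a vertex $x'$ of the same graph, of the kind described in the statement, such that:
\begin{itemize}
\item its row is not equal or $\Psi$-adjacent to the row of $x$ or of a neighbour of $x$;
\item no neighbour of $x'$ has its row equal or $\Psi$-adjacent to that of $x$.
\end{itemize}
These conditions exclude at most $(2\Delta+1)(d+1)$ vertices. Exchanging $x$ and $x'$ puts all their edges on distinct pairs outside $\Psi$, a contradiction.
\end{proof}

\section{Removing collisions from a row-sum matrix}\label{sec:rsm}
Consider a sequence of lists as in Theorem \ref{main}, with $n\geq K\to\infty$, each having a row-sum matrix in which no two $K$-rare edges collide. Let $N_\delta$ be the total number of vertices of deviation $\delta$. Passing to a subsequence, we may assume that each non-zero $\delta\in[-\Delta,\Delta]$ is of one of three kinds:
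\begin{itemize}
\item \emph{thin}, if $N_\delta=O(n)$;
\item \emph{medium}, if $N_\delta/n\to\infty$ and $N_\delta=o(n^2)$;
\item \emph{thick}, if $N_\delta=\Omega(n^2)$.
\end{itemize}
We apply the same words to vertices of deviation $\delta$. Let $g$ be the gcd of the thick values, and $g_1$ that of the thick and medium values together. The gcd of the empty set is $0$, and congruence modulo $0$ is equality.

Put $R=n-1-\sum r_i$, so that all the deviations add up to $nR$. Given placements of the graphs, let $\sigma(v)$ be the sum of the deviations in row $v$.

\begin{theorem}\label{pinning}
The thin and medium vertices can be placed with no collisions, with $o(n)$ of them in each row, and with $\sigma(v)\equiv R\pmod g$ for every row $v$.
\end{theorem}

We place the thin vertices in Section \ref{sec:thin} and the medium ones in Section \ref{sec:medium}.

\subsection{The thin vertices}\label{sec:thin}
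\begin{lemma}\label{thin}
The thin vertices can be placed with no collisions, with $O(1)$ of them in each row, and with $\sigma(v)\equiv R\pmod{g_1}$ for every $v$.
\end{lemma}
\begin{proof}
Suppose that there are at most $\Lambda n$ thin vertices. Take a constant $L$ large in terms of $\Lambda$ and $\Delta$, and then $K_0$ large in terms of $L$. In this proof, special and rare refer to $K_0$. Delete all entries of the given matrix that are not thin. The congruences hold, and no two rare edges collide, since eventually $K\geq K_0$.

We first bound the number of entries in a row. Suppose that row $u$ has more than $L$ entries. Choose a row $v$ with at most $2\Lambda$ entries, none of them rare, and consider the entries of $u$ in columns where $v$ is empty. If $g_1>0$, select $g_1$ of them with equal deviation. If $g_1=0$, their deviations have sum at most $4\Lambda\Delta$ in absolute value. Hence a positive value $a$ and a negative value $-b$ each occur at least $\Delta$ times, and we select $b$ entries of deviation $a$ and $a$ entries of deviation $-b$.

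Move the selected entries to $v$. This preserves the congruences, creates no collision of rare edges, and leaves at most $L$ entries in $v$. By repetition, we may assume that every row has at most $L$ entries. The edges between placed vertices then define a graph on $V$ of maximum degree at most $\Delta L$, in which we measure distances.

If two edges collide, one of them has an end $x_0\in V(F_i)$ that is not rare. Let $v_0$ be its row. If $F_i$ is special, then the class of $x_0$ has more than $K_0$ members, and we exchange $x_0$ with one whose row is at distance at least $3$ from $v_0$.

If $F_i$ is not special, we build a chain. Suppose that $x_j\in V(F_i)$ lies in row $v_j$, has deviation $\delta$, and has a class of size $s$. There are at least $(K_0-L)s$ vertices of deviation $\delta$ in columns where $v_j$ is empty. At most $2\Delta sL$ of them share a row with a vertex of $F_i$ whose class has size at most $s$. Only a number bounded in terms of $L$ and $\Delta$ lie within distance $2$ of $v_0,\ldots,v_j$. Choose one, $x_j'$, of neither kind, and let $v_{j+1}$ be its row. If column $i$ is empty in this row, stop. Otherwise let $x_{j+1}$ be its entry and continue. The class sizes increase strictly, so we stop within $2\Delta$ steps. Now move every $x_j$ to $v_{j+1}$ and every $x_j'$ to $v_j$.

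In both cases, each row keeps its sum and its number of entries. The rows involved are at mutual distance at least $3$, so no edge at a moved vertex collides afterwards. Thus a collision has been removed and none has been created, and we repeat until none is left.
\end{proof}

\subsection{The proof of Theorem \ref{pinning}}\label{sec:medium}
Start from Lemma \ref{thin}. We are done if no value is medium, so suppose otherwise, and let $M$ be the number of medium vertices. Write the gcd of the medium values as $g_2=\sum m_\delta\delta$, with fixed integers $m_\delta$. Multiplying the edges of a bounded-degree expander (see \cite{HLW}), we obtain a bounded-degree multigraph $E$ on $V$ in which at least $8\Delta\max|m_\delta|\cdot|U|$ edges leave each set $U$ with $|U|\leq n/2$.

For each medium $\delta$ and each of the two orientations $(u,v)$ of each edge of $E$, choose a new vertex of deviation $\delta$. Place it in row $u$. Give it a temporary \emph{twin}, with the same neighbours and deviation $0$, in row $v$ of the same column. We require that these two cells were empty, that the vertex has no thin or previously chosen neighbour, and that no graph supplies more than $n/(2\Delta+2)$ chosen vertices. Only $O(n)$ candidates are excluded, so the choices can be made greedily.

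Call the vertices placed so far, including twins, \emph{frozen}. Each row has $O(1)$ of them. Call the other medium vertices \emph{free}.

Each graph has at most $n-n/(2\Delta+2)$ frozen and free vertices. A graph with at least $n/4$ of them forms a \emph{batch} by itself. Group the other graphs into batches with between $n/4$ and $n/2$ such vertices, allowing one smaller batch. The number of batches is $b=\Theta(M/n)$, so $b\to\infty$ and $b=o(n)$.

Form an $n\times b$ array, and \emph{block} a cell if its batch has a frozen vertex in its row. We place the free vertices of each batch in distinct unblocked cells of its column, with no collisions. This can be done greedily, since $\Omega(n)$ cells are available and only $O(b)$ would cause a collision. Among all such placements, take one that minimizes $\sum_v\sigma(v)^2$.

We claim that every $\sigma(v)$ is within $4\Delta$ of a median $\mu$ of the row-sums. Give each cell the deviation of its free vertex as its value, or $0$ if it has none. Let $d(u,v)$ be the number of batches in which rows $u$ and $v$ have different values. Every batch has $\Omega(n)$ cells of value $0$, and there are $M-O(n)$ free vertices. Hence
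\begin{equation}\label{differ}
\sum_v d(u,v)=\Omega(nb)\quad\text{for every }u.
\end{equation}

Let $a(u,v)$ be the number of batches in which the cells of $u$ and $v$ cannot be exchanged, because one is blocked or a collision would arise. Then $\sum_v a(u,v)=O(n+b^2)=o(nb)$ for every $u$.

Call $u$ and $v$ \emph{far} if $|\sigma(u)-\sigma(v)|>2\Delta$. In that case, if $\sigma(u)>\sigma(v)$, then an exchange in any batch where $u$ has the larger value would reduce $\sum\sigma^2$. So there are at most $a(u,v)$ such batches. The differences of the values have sum at least $-O(1)$, whence $d(u,v)\leq(2\Delta+1)a(u,v)+O(1)$. Therefore, for every $u$, the rows far from $u$ contribute $o(nb)$ to \eqref{differ}.

Suppose that $\sigma(u)>\mu+4\Delta$. If $v$ is not far from $u$, then both are far from the at least $n/2$ rows $w$ with $\sigma(w)\leq\mu$. Averaging $d(u,v)\leq d(u,w)+d(v,w)$ over these rows gives $d(u,v)=o(b)$. This contradicts \eqref{differ}. The case $\sigma(u)<\mu-4\Delta$ is symmetric, and the claim follows.

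Next we find integers $z(v)$ with sum zero such that $|z(v)|\leq8\Delta$ and
\[\sigma(v)+g_2z(v)\equiv R\pmod g.\]
Note that $g_1=\gcd(g,g_2)$ divides each $R-\sigma(v)$, and that $\sum_v(R-\sigma(v))\equiv0\pmod g$. If $g=0$, take $z=(R-\sigma)/g_2$ and use the claim. If $g>0$, solve the congruence in all rows but one. Choose the last residue so that the residues sum to zero; it solves its congruence too. Then take representatives in $[-g,g)$ with sum zero.

For each medium $\delta$, apply (F1) to $E$ and $m_\delta z$. For each resulting arc, move the corresponding chosen vertex to the cell of its twin. Deleting the twins gives the required placement. \qed

\section{Switches from matrices over cyclic groups}\label{sec:switch}
Fix a prime $h>\max\{101,\Delta\}$ and let $D=h\Delta$.

A \emph{gadget} is a list of graphs, its \emph{states}, on a common set of \emph{points}. We need two kinds.

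A \emph{switch} has distinct \emph{centres} $c_1,\ldots,c_k$, where $1\leq k\leq101$, and \emph{hubs} $b_1,\ldots,b_k$. Hubs may be repeated, but they differ from the centres. Its states are the graphs $\{c_{\pi(j)}b_j:1\leq j\leq k\}$, for all permutations $\pi$.

A \emph{$\delta$-adjuster at $(x,y)$} has two states. The first consists of two vertex-disjoint graphs, in which $x$ and $y$ respectively are adjacent to all other vertices, with $\deg(x)-\deg(y)=\delta$ and both degrees at most $\Delta$. \emph{Flipping} the adjuster exchanges $x$ and $y$, and so transfers $\delta$ from the degree of $x$ to that of $y$.

\subsection{Carrying switches}
A \emph{unit} is an $n$-vertex graph with an independent set of $o(n)$ \emph{pins}, which meet $o(n)$ edges and have distinct prescribed \emph{target} rows. All other vertices have degree at most $D$.

\begin{lemma}\label{carrier}
There is a $\kappa=\kappa(\Delta)>0$ with the following property. Let $r\geq1$, and let $B_a$ $(a\in\Z_h)$ be units whose unpinned vertices have degree at most $\Delta$, each with at least $n/(5\Delta^2)$ unpinned vertices of degree $r$. Let at most $\kappa n$ disjoint switches on $V$ be given, avoiding all targets. Then there is a graph $B$ on $V$ such that:
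\begin{enumerate}
\item the targets and the points of the switches form an independent set;
\item whichever states of the switches are added to $B$, the result decomposes into copies of the $B_a$ with all pins on their targets.
\end{enumerate}
\end{lemma}
\begin{proof}
For $1\leq j\leq101$, let $A_j$ be the $h\times r$ matrix with entries
\[A_j(a,c)=(a+jc,\,c),\qquad a\in\Z_h,\quad 1\leq c\leq r.\]
Column $c$ is a permutation of $\Z_h\times\{c\}$, so all these matrices have the same set of entries. Since $h$ is prime, a row of $A_j$ and a row of $A_{j'}$ with $j\neq j'$ share at most one entry, and they share none if they have the same index $a$. The entry $o=(0,1)$ lies in row $-j$ of $A_j$.

For each switch, identify the entries other than $o$ with a set $W\subset V$. These sets are chosen disjoint from one another, from the switches and from the targets. In each $B_a$, choose a vertex $x_{a,j}$ of degree $r$ for each centre $c_j$ of each switch. For small $\kappa$, the closed neighbourhoods of these vertices can be taken disjoint, mutually non-adjacent, and neither containing nor adjacent to a pin.

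Place $x_{a,j}$ on $c_j$, and place its neighbours on the entries of row $a$ of $A_j$, reading $b_j$ for $o$. Place the pins on their targets. By the properties above, these placements are injective and have no collisions, even if hubs are repeated. Complete them by Lemma \ref{swap}, with $\Phi$ the complete graph on the targets and the points of the switches.

The neighbourhood of $c_j$ in the union is exactly $W\cup\{b_j\}$. Let $B$ be the union with all edges $c_jb_j$ removed. Moving $x_{a,j}$ to $c_{\pi(j)}$ for all $a$ and $j$ replaces the edges $c_jb_j$ by $c_{\pi(j)}b_j$ and leaves the rest of the union unchanged.
\end{proof}

We call $B$ a \emph{carrier}. It is itself a unit, whose pins are its vertices on the targets.

\subsection{Matrices with zero row-sums}
A \emph{flow} on $\Z$ or $\Z_n$ is a finite integer combination of symbols $[x,a]$, where $x$ lies in the group and the \emph{step} $a$ is a positive integer. We set $[x,0]=0$ and $[x,-a]=-[x-a,a]$. We regard $[x,a]$ as an arc from $x$ to $x+a$, and call a flow a \emph{circulation} if it is conserved at each point. A flow is \emph{$c$-bounded} if the coefficient of each $[x,a]$ is at most $c(a)$ in absolute value.

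A row $\mathbf a=(a_1,a_2,a_3,a_4)$ of integers with sum zero in the group has the circulations
\[\mathbf a_x=\sum_{j=1}^4[x+a_1+\cdots+a_{j-1},\,a_j]\]
as its \emph{translates}.

\begin{lemma}\label{filling}
Let $c:\{1,\ldots,n-1\}\to\Z_{\geq0}$ have sum $N$. There is an integer matrix with four columns and $O(N+n^{9/10})$ rows, all row-sums being zero in $\Z_n$, such that every $c$-bounded circulation on $\Z_n$ is a sum of translates of rows, each translate of each row being used at most once.
\end{lemma}
\begin{proof}
We allow coefficients $\pm1$, since the rows $(-a_4,-a_3,-a_2,-a_1)$ can be added at the end. Identify $\Z_n$ with $\{0,\ldots,n-1\}$. Using $c(a)$ copies of $(a,n-a,0,0)$, replace $[x,a]$ by $[x,a-n]$ whenever $x+a\geq n$. This leaves a circulation on $\Z$, with a bound of sum $2N$. From now on we use only translates $\mathbf a_x$ with $x$ in an interval of length less than $2n$, so doubling the rows takes care of reduction modulo $n$.

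Write each step as $a=a'+a''$, where $0\leq a'<\lceil\sqrt n\,\rceil$ and $\lceil\sqrt n\,\rceil$ divides $a''$. With $2N$ rows of the form $(a',a'',-a,0)$, we pass to a circulation whose bound has sum at most $4N$ and is supported on $O(\sqrt n)$ steps.

Let $m=\lceil n^{2/5}\rceil$. We describe a reduction for a circulation $w$ whose bound $c'$ has sum $N'$ and is supported on $s$ multiples of $u$. By the integrality of circulations, $w=\sum_{j\in\Z_m}w_j$, where each $w_j$ is an integer circulation whose coefficients are those of $w/m$ rounded up or down. (Round $w/m$, subtract, and use induction on $m$.)

Put $\phi_j(x)=x-ui$, where $0\leq i<m$ and $i\equiv\lfloor x/u\rfloor-j\pmod m$. Then $\phi_j(x+a)=x+a-ui'$, where $i'$ is the remainder of $i+a/u$ modulo $m$. Thus $\phi_j$ turns the step $a$ into
\[a^*=um\left\lfloor\frac{i+a/u}{m}\right\rfloor.\]
The translate at $x$ of the row $(a,-ui',-a^*,ui)$ is
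\[[x,a]-[\phi_j(x),a^*]+[x+a,-ui']-[x,-ui].\]
When we sum with the coefficients of $w_j$, the last two terms cancel by conservation. So these translates replace $w_j$ by its image under $\phi_j$.

Since $x$ and $i$ determine $j$, we need only $\lceil c'(a)/m\rceil$ rows for each pair $(a,i)$, and hence at most $N'+ms$ rows in all. For the same reason, the sum of the images has a bound of sum at most $N'+ms$. This bound depends only on $c'$ and is supported on at most $2s$ multiples of $um$.

Apply the reduction with $u=1,m,m^2$. This takes $O(N+n^{9/10})$ rows. Before the last application, all ends of arcs lie in $(-m-m^2,n)$, so all steps are less than $2n\leq m^3$. After it, the only possible step is $m^3$. A finite circulation on $\Z$ with a single step is zero.
\end{proof}

\subsection{A network of switches}
Let $S=-S$ be a non-empty subset of $\Z_n$ with $2s\neq0$ for all $s\in S$, and suppose that there is an element $\tau\notin S\cup\{0\}$. Let $X=\mathrm{cay}(\Z_n,S)$ and $0\leq\ell\leq|S|/2$. For each thick $\delta$, fix the isomorphism type of a $\delta$-adjuster.

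\begin{theorem}\label{network}
There are a set $\Omega$ of \emph{auxiliary} points on which $\Z_n$ acts freely, a list of gadgets on $V\cup\Omega$ consisting of orbits of $n$ translates, and an invariant graph $P^*$ on $V\cup\Omega$, with the following properties.
\begin{enumerate}
\item $|\Omega|=O(n|S|+n^{19/10})$. Each auxiliary point and each pair of rows lies in $O(1)$ gadgets. No gadget has two auxiliary points from one orbit. Each edge of $P^*$ has an auxiliary end and lies within a gadget.
\item The gadgets are switches, together with one $\delta$-adjuster of the given type at $(x,y)$ for each thick $\delta$ and each ordered pair $(x,y)$ adjacent in $X$.
\item Suppose that some adjusters are flipped, which changes the total degree at each row $v$ by $b(v)$. Let $L\subseteq X$ have an orientation with out-degree $\ell$ and in-degree $\ell+b(v)$ at each $v$. Then the switches can be set so that the states of all gadgets decompose $P^*\cup L$.
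\end{enumerate}
\end{theorem}
\begin{proof}
Every construction below is repeated at all $x\in V$ by translation. A \emph{link} is an auxiliary point joined in $P^*$ to two points, its \emph{tail} and its \emph{head}. The gadget for which it is created covers one of these two edges. The link is \emph{active} if this is the edge to the tail. A link between rows is given an integer step congruent to head minus tail. Unless specified, this step lies in $\{1,\ldots,n-1\}$.

\emph{Covering $L$.} Take an $(S,\ell)$-template with parts $A$ and $Y\cup S$. Put $p_s=x+s$ for $s\in S$. For $y\in Y$, let $p_y$ be a new auxiliary point, and put $xp_y$ in $P^*$. For each edge $az$ of the template, with $a\in A$, create a link $c_{az}$ with tail $x+\tau$ and head $p_z$.

For each $a\in A$, take a switch whose centres are $x$ and the $c_{az}$, and whose hubs are $x+\tau$ and the corresponding $p_z$. Match $A$ to $Y\cup\{s:x\to x+s\text{ in }L\}$. If $a$ is matched to $z$, let its switch cover $xp_z$ and make $c_{az}$ its only active link. This covers all the edges $xp_y$ and the edges of $L$ directed out of $x$.

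Exactly one link with head $p_y$ is active. So the remaining edges of the links with head $p_y$ are covered by one further switch. Its centres are these links, and its hubs are $p_y$ once and $x+\tau$ otherwise. From now on we consider only links between rows.

\emph{Adjusters.} All points of an adjuster at $(x,y)$, other than $x$ and $y$, are new links between $x$ and $y$. They are directed so as to be inactive in the first state. The edges among these points belong to $P^*$. At a row $v$, the active links of the adjusters have net inflow $-b(v)$, and those of the preceding step have net inflow $b(v)$. Hence the active links form a circulation $w$. It is $c$-bounded, where $c(a)$ counts the orbits of links with step $a$, and $\sum c(a)=O(|S|)$.

\emph{Cancelling $w$.} Take the matrix of Lemma \ref{filling}. In each row, discard the entries divisible by $n$. If some entries $a_1,\ldots,a_k$ remain, put $x_j=x+a_1+\cdots+a_j$, so that $x_k=x_0=x$. Create links with tail $x_{j-1}$, head $x_j$ and step $a_j$, and a switch with these links as centres and with hubs $x_1,\ldots,x_k$. It can make all its links active, or all inactive. Set these switches according to an expression of $-w$ given by the lemma.

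For $a>0$ and $x\in V$, let $Z^+$ be the set of links with tail $x$ and step $a$. Let $Z^-$ be the set of those with tail $x+a$ and step $-a$. These two sets now have equally many active links. It follows that the set $Z'$ of links in $Z=Z^+\cup Z^-$ whose edge to $x$ is uncovered always has size $|Z^+|$.

\emph{Covering the remaining edges.} If $Z\neq\emptyset$, take a $(Z,|Z^+|)$-template with parts $A$ and $Y\cup Z$. For each of its edges, create an auxiliary point joined in $P^*$ to $x$ and $x+a$. For each of its vertices, take a switch whose centres are the points of the incident edges, together with the link itself if the vertex is in $Z$. At vertices of $A$, the hubs are $x$ once and $x+a$ otherwise. At the other vertices, they are $x+a$ once and $x$ otherwise.

Match $A$ to $Y\cup Z'$. At each matched vertex, give the single hub to the point of the matching edge. At each unmatched vertex, give it to the link. Every remaining edge is then covered exactly once.

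\emph{Separating the rows.} It remains to ensure that a pair of rows lies in few gadgets. For each switch built so far and each hub $p\in V$ of it, of multiplicity $j$ say, do the following. Let $U$ be the set of centres, omitting $x$ if $p=x+\tau$ in a switch with centre $x$. Replace $p$ by a new auxiliary point $p'$, joined in $P^*$ to all of $U$. Add a switch with centres $U$ whose hubs are $p$, taken $j$ times, and $p'$, taken $|U|-j$ times. Together the two switches can cover the edges at $p'$ and the edges that were covered before. Now two rows share a gadget only if they are adjacent in $X$, and then they share $O(1)$ gadgets. The other assertions of part 1 are clear from the construction.
\end{proof}

\section{Placing almost all vertices}\label{sec:nibble}
A \emph{slot} for a gadget in a graph is a set of vertices identified with the points of the gadget. The slots of a graph are always disjoint, and their union is independent. We \emph{fill} a slot by adding a state. Two vertices are \emph{close} if they are at distance at most $2$ after each slot has been made a clique.

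Consider a list of gadgets on $V$ that consists of orbits of $n$ translates. Suppose that each gadget has at most $k$ points, and that each pair of rows lies in $O(1)$ gadgets. Fix an integer $C>4k^2$. Let $B_i$ $(i\in I)$ be $O(n)$ graphs on $n$ vertices, of maximum degree at most $D$. Suppose that each orbit has its own \emph{team} of $C$ of these graphs, each with $m=\lceil n/C+n^{2/3}\rceil$ slots for that gadget. The other graphs have no slots.

\begin{theorem}\label{nibble}
There is a $c=c(D)>0$ with the following property. Fix $\eta>0$, let $G$ be $p$-typical, and suppose that $\sum e(B_i)\leq(p-\eta)n^2/2$. Given $O(1)$ subsets $\cY$ of the disjoint union of the $V(B_i)$, there are placements such that:
\begin{enumerate}
\item each gadget has one slot of its team placed on it, the other slots are unplaced, and the edges with both ends placed occupy distinct edges of $G$;
\item all but $O(n^{2-c})$ vertices are placed, and
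$\sum_v\big|\cY(v)-|\cY|/n\big|=O(n^{2-c})$ for each $\cY$, where $\cY(v)$ counts its members in row $v$;
\item any two rows hold close vertices in only $O(n^{1/10})$ graphs.
\end{enumerate}
\end{theorem}
\begin{proof}
Give the vertices in slots colour $0$. By the Hajnal-Szemer\'edi theorem, colour the other vertices of each graph equitably with $1,\ldots,q$, where $q=D^2+1$, so that close vertices get different colours. For $1\leq j\leq q$, add to the given sets the set $\cY_j$ of vertices of colour less than $j$ that have a neighbour of colour $j$. Such a neighbour is unique, so $\sum|\cY_j|=\sum e(B_i)$. We place one colour at a time, maintaining parts 2 and 3 for the colours treated. The exponent $c$ may decrease in each round.

\emph{The slots.} In each orbit, the graph of intersecting translates has maximum degree less than $k^2$. Fix a partition of it into $k^2$ independent sets. Each translate chooses a uniformly random ordering of the team. Going through the independent sets in turn, assign each translate to the first graph in its ordering that has received no intersecting translate.

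By symmetry, each translate goes to each graph with probability $1/C$. Changing one ordering affects $O(1)$ assignments, so with very high probability each graph receives $n/C\pm n^{2/3}$ translates. Assign these to its slots by a uniformly random injection.

A given vertex of a slot lands in a given row with probability $(1+O(n^{-1/3}))/n$, and the teams are independent. This gives part 2 for colour $0$ with high probability. Two rows share a slot in $O(1)$ graphs. Given the assignment of translates to graphs, they hold close vertices of different slots with probability $O(1/n)$, independently in each graph. This gives part 3.

\emph{Auxiliary digraphs.} Put $p_j(v)=|\cY_j|/n^2+\eta/(2q)$ for $v\in V$. Put $p_j(i)=(1-k_i/C)/q$ for $i\in I$, where $k_i$ is the size of the slots of $B_i$, or $0$ if it has none. We define digraphs $\Gamma_1,\ldots,\Gamma_q$ with arcs from $V\cup I$ to $V$. Each edge of $G$ independently becomes an arc of at most one of them, each direction in $\Gamma_j$ having probability $p_j(v)/p$. Each pair $(i,v)$ such that $B_i$ has no vertex in row $v$ becomes an arc of a uniformly random $\Gamma_j$.

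Write $N_j(Z)$ for the common out-neighbourhood of $Z$ in $\Gamma_j$, with $N_j(\emptyset)=V$. By bounded differences, applied to these choices and to the orderings, we may assume that
\begin{equation}\label{typ}
|N_j(Z)|=n\prod_{z\in Z}p_j(z)+O(n^{2/3})
\end{equation}
whenever $|Z|\leq2D+2$ and $Z$ contains no two members of one team.

\emph{Round $j$.} Let $\cX$ be the set of vertices of colour $j$. For $x\in\cX\cap V(B_i)$, let $Z_x$ consist of $i$ and the rows of the placed neighbours of $x$. For each $v\in N_j(Z_x)$, form the hyperedge $\{x\}\cup\{(z,v):z\in Z_x\}$, with weight $f(x,v)=1/|N_j(Z_x)|$. Any matching of these hyperedges extends the placements in accordance with part 1.

Put $\cX_z=\{x:z\in Z_x\}$. Then $|\cX_z|=O(n)$, and part 3 gives $|\cX_z\cap\cX_{z'}|=O(n^{1/10})$ for $z\neq z'$. So each arc has weight $O(1)$, and each pair of vertices of the hypergraph has weight $O(n^{-9/10})$. Moreover $|\cX_i|\leq|N_j(i)|+O(n^{2/3})$ for $i\in I$. By part 2 for $\cY_j$, we have $|\cX_w|\leq|N_j(w)|$ for all but $O(n^{1-c})$ rows $w$.

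Let either $Z=\{z\}$ and $\cY=\cX_z$, or $Z=\emptyset$ and $\cY\subseteq\cX$. The function $F(v)=\sum_{x\in\cY}f(x,v)$ is supported on $N_j(Z)$ and has sum $|\cY|$. Also
\[\sum_vF(v)^2=\sum_{x,x'\in\cY}\frac{|N_j(Z_x\cup Z_{x'})|}{|N_j(Z_x)|\,|N_j(Z_{x'})|}.\]
By \eqref{typ}, a term equals $(1+O(n^{-1/3}))/|N_j(Z)|$, unless $Z_x\cap Z_{x'}\neq Z$ or $x$ and $x'$ lie in different graphs of one team. Every term is $O(1/n)$. Each $x$ has $O(n^{1/10})$ exceptional partners when $Z=\{z\}$, and $O(n)$ when $Z=\emptyset$. Hence
\begin{equation}\label{variance}
\sum_{v\in N_j(Z)}\Big(F(v)-\frac{|\cY|}{|N_j(Z)|}\Big)^2=
\begin{cases}O(n^{2/3})&\text{if }Z=\{z\},\\ O(n^{8/3})&\text{if }Z=\emptyset.\end{cases}
\end{equation}

By the first case, only $O(n^{2-c}+n^{11/6})$ arcs have weight above $1+2n^{-1/12}$. Delete the hyperedges through them, and divide the remaining weights by $1+2n^{-1/12}$. After decreasing $c$, the total weight lost is $O(n^{2-c})$. Now apply Corollary \ref{fractional} to the following sets of hyperedges.
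\begin{itemize}
\item For each row $v$, and each $\cY$ that is given or equals $\cX$, take the hyperedges that put a member of $\cY$ in row $v$. The second case of \eqref{variance} and the Cauchy-Schwarz inequality give part 2.
\item For distinct rows $v$ and $w$, take the hyperedges that put in row $v$ a vertex close to one already in row $w$. They have weight $O(1)$, which gives part 3.\qedhere
\end{itemize}
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec:main}
\noindent\textbf{Theorem \ref{main}.}
\emph{For every $\Delta$ there is a $K$ with the following property. For $n\geq K$, a list of $n$-vertex graphs of maximum degree at most $\Delta$ decomposes $K_n$ if and only if it has a row-sum matrix in which no two $K$-rare edges collide.}

\begin{proof}
Necessity is clear. If sufficiency fails for every $K$, there is a sequence of counterexamples as in Section \ref{sec:rsm}. Pin the thin and medium vertices to the rows given by Theorem \ref{pinning}. All other deviations are multiples of $g$. Hence, for any complete placements that respect the pins,
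\begin{equation}\label{congruence}
\text{the degrees in each row have sum congruent to $n-1$ modulo $g$.}
\end{equation}

\emph{Step 1: forming units.} A graph with fewer than $n/8$ edges has $r_i=0$. Combine such graphs into vertex-disjoint unions with between $n/8$ and $n/4$ edges, ignoring isolated vertices and allowing one smaller union.There are $o(n^2)$ pins. So, for some $\xi\to0$, only $o(n)$ of the present graphs have more than $\xi n$ pins. Call these graphs, and the smaller union, \emph{heavy}. In each union, identify pins with equal targets and restore the order to $n$ with isolated vertices.

Place the heavy graphs completely by Lemma \ref{swap}, avoiding the pairs occupied by edges between pins. The lemma applies with $d=o(n)$, using the vertices of deviation $0$. Let $Q$ be the graph on $V$ formed by the heavy graphs and all edges between pins. It has maximum degree $o(n)$.

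Removing these graphs and edges leaves between $(1-o(1))n/\Delta$ and $5n$ units, each with at least $n/8-o(n)$ edges. Each row is the target of $o(n)$ pins, of total degree $o(n)$; this will remain true throughout. By the pigeonhole principle:
\begin{itemize}
\item for some $r\geq1$, there are $\Omega(n)$ units as in Lemma \ref{carrier};
\item for each thick $\delta$, there is a type of $\delta$-adjuster such that $\Omega(n)$ units contain $\Omega(n)$ copies of its first state. Each copy is induced by the closed neighbourhoods of two vertices, of deviations $\delta$ and $0$. The copies are disjoint, mutually non-adjacent, and neither contain nor are adjacent to a pin.
\end{itemize}
Deleting the edges of such a copy makes a slot, and filling it with either state restores a copy of the unit.

Choose a large integer $C$. Then choose positive constants
\[\rho,\quad\gamma,\quad\nu,\quad\theta,\quad\zeta,\quad 1/J\]
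in this order, each sufficiently small in terms of everything before it, with $J$ an integer. When one of these six appears inside $O(\cdot)$ or $\Theta(\cdot)$, the implied constant depends only on $\Delta$.

\medskip
\emph{Step 2: placing the network.} Split the differences $s$ with $2s\neq0$ at random. This gives typical Cayley graphs $X=\mathrm{cay}(\Z_n,S)$, $T$ and $G$, of densities $\gamma$, $\rho$ and $p=1-\gamma-\rho$. Apply Theorem \ref{network} with $\ell=\lfloor|S|/2-\nu n\rfloor$.

Call two points \emph{collinear} if they share a gadget. We map the auxiliary points to $V$ equivariantly, one orbit at a time, leaving the rows where they are. We require that collinear pairs with an auxiliary end go to distinct edges of $T$. We also require that points collinear with a common auxiliary point go to distinct rows. By typicality, each point has at least $\rho^{O(1)}n$ possible images adjacent in $T$ to the collinear points already placed. Only $O(\gamma n)$ of these repeat a difference or violate the second requirement, so the map exists.

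For each orbit of edges of $T$ not in the image of $P^*$, add an orbit of single-edge switches. Each joins a row to a new auxiliary point, is added to $P^*$, and is mapped to one of these edges. Now the image $P$ of $P^*$ equals $T$, and each pair of rows lies in $O(1)$ gadgets.

Apply part 3 of Theorem \ref{network} to a $2\ell$-regular Cayley subgraph of $X$. All states of a switch have the same degrees. So, if no adjuster is flipped,
\begin{equation}\label{stubs}
\text{the states of the gadgets have total degree $\deg_P(v)+2\ell$ at row $v$.}
\end{equation}
This remains valid if the auxiliary points are later moved, provided that the map stays injective on each gadget and on the edges of $P^*$. It also shows that there are at most $\rho n$ orbits of gadgets.

Give each orbit a team of $C$ units with $\lceil n/C+n^{2/3}\rceil$ slots each. For switches we use carriers from Lemma \ref{carrier}, regarded as abstract graphs. For adjusters we use the units found in Step 1. There are enough units, as $\rho$ is small.

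Set aside a further list $\cR$ of units as in Lemma \ref{carrier}, with $(\nu+\theta)n^2+O(n)$ edges in all and with $|\cR|$ divisible by $h$. By \eqref{stubs}, the units outside $\cR$ have $(p-2\theta+o(1))n^2/2$ edges in all.

\medskip
\emph{Step 3: placing almost everything.} Split the units outside $\cR$ into $J$ groups of size $O(n/J)$, keeping each team together. Ignore the edges at pins for now. If group $j$ has $e_j$ edges, give it a typical Cayley subgraph of $G$ of density $2e_j/n^2+\theta/J$, these subgraphs being edge-disjoint. Apply Theorem \ref{nibble} to each group. As the sets $\cY$, take the vertices of each degree, and the vertices within distance $2$ of a pin in the full units.

Call a row \emph{bad} for a group if some $\cY(v)$ differs from $|\cY|/n$ by more than $n^{1-c/2}$, or if the row holds more than $n^{1-c/2}$ vertices with an unplaced neighbour. Each group has $O(n^{1-c/2})$ bad rows.

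Translate all the placements of each group by an independent uniformly random element of $\Z_n$. This preserves its Cayley graph and its orbits of gadgets. The probability that a given row is bad for more than $2/c$ groups is $o(1/n)$, so we may assume that no row is. Hence the placed vertices in each row have total degree at least $(p-O(\theta))n$. Furthermore, for each row there are only $O(n/J)$ units in which it is empty, holds a vertex with an unplaced neighbour, or holds a vertex within distance $2$ of a pin.

\medskip
\emph{Step 4: restoring the pins.} We may replace $Q$ and all the targets by their images under any permutation $\pi$ of $V$. Choose $\pi$ uniformly at random. A placed vertex is \emph{hit} if one of the following holds:
\begin{itemize}
\item its row is the new target of a pin of its unit;
\item it is an end of a placed edge that lies in $\pi(Q)$;
\item it lies in a slot and represents an auxiliary point with an edge of $P^*$ that is mapped into $\pi(Q)$.
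\end{itemize}
We claim that, with high probability, each unit has $o(n)$ hit vertices, and each row holds $o(n)$ vertices that are hit or close to a hit vertex.

The hit vertices in a row $w$ itself number $o(n)$ for every $\pi$. Each of the other counts is bounded by the number of events that occur in a certain list of $O(n)$ events. These have the form $u\in\pi(U)$, with $|U|=o(n)$, or $uu'\in\pi(Q)$. By part 3 of Theorem \ref{nibble}, each row plays the role of $u$ only $O(n^{1/10})$ times in a list.

Condition on $\pi^{-1}$ at the $O(n^{3/4})$ rows that appear in more than $n^{1/4}$ events. Only $o(n)$ events have $u$ among these rows. Every other event has conditional probability $o(1)$, and a transposition of the other rows changes the count by at most $2n^{1/4}$. Bounded differences now gives the claim. Fix such a $\pi$, and write $Q$ for $\pi(Q)$.

\emph{Discard} the $o(n)$ units with more than $n^{1-c/2}$ unplaced vertices; discarded units will be placed again in Step 6. \emph{Evict} each gadget whose unit is discarded or whose slot has a hit vertex. Each row lies in $o(n)$ evicted gadgets. Fill their slots, and all unused slots, with arbitrary states, and cease to regard these as slots.

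Consider the auxiliary points that have an edge mapped into $Q$. All their gadgets have been evicted. Move these points one at a time, so that their edges occupy unused edges of $X-Q$. Keep the rows of collinear points distinct, and also those of points collinear with a common auxiliary point. There are $o(n^2)$ moves, so we can limit each row to receiving $o(n)$ points while excluding only $o(n)$ rows. Then $o(n)$ edges are used at each row, and typicality always provides a choice. The new image, still called $P$, avoids $Q$ and differs from $T$ in $o(n)$ edges at each row. Replace each evicted adjuster by evicted single-edge switches, one for each edge of its first state.

Restore the edges at pins. In a unit that has not been discarded, call an unpinned vertex \emph{loose} if it is unplaced, is hit, lay in the slot of an evicted gadget, or is adjacent to a pin. Each unit has $o(n)$ loose vertices. Remove the pins and the loose vertices from their rows. Put the pins on their targets, which are now empty, and put the loose vertices in the remaining rows.

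By Step 3 and the claim, each row holds a pin, a loose vertex or a neighbour of a loose vertex in at most $\zeta n$ units. Call an edge \emph{sound} if it has no loose end. The sound edges occupy distinct edges of $G-Q$, and at least $(p-O(\theta))n$ of them meet each row.

\medskip
\emph{Step 5: moving the loose vertices.} Discard each placed unit outside the teams independently with probability $\theta$. Call a pair of rows \emph{free} if it is not in $T\cup X\cup Q$ and is not occupied by a sound edge of a retained unit.

Fix a unit, a row $u$, and a set $A$ of at most $D$ other rows. A \emph{partner} is a vertex $x'$ of the unit such that:
\begin{itemize}
\item $x'$ is not pinned, in a slot, loose, or adjacent to a loose vertex;
\item its row is not in $A\cup\{u\}$, and forms a free pair with each row of $A$;
\item the row of each neighbour of $x'$ forms a free pair with $u$.
\end{itemize}
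At least $n/2$ vertices satisfy the first condition. Since $\rho$ is small, the union of $T\cup X\cup Q$ with the sound edges of the teams and of the fixed unit has maximum degree at most $n/(20D)$. So at least $n/3$ vertices are partners with probability at least $\theta^{2D}$. The fate of one unit affects only $O(1)$ of them. We may therefore assume that there are at least $\theta^{2D}n/4$ partners for every choice of the unit, $u$ and $A$, and that $O(\theta n)$ units are discarded.

Treat the loose vertices $x$ of the retained units in turn. Let $u$ be the row of $x$, and let $A$ consist of the current rows of its neighbours. Exchange $x$ with a partner $x'$ such that:
\begin{itemize}
\item neither $x'$ nor any of its neighbours has been moved in this step;
\item none of the required free pairs has been used before;
\item no row holding $x'$ or a neighbour of $x'$ has already served $\zeta n$ times in one of these two roles.
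\end{itemize}
There are $o(n)$ exchanges in each unit, so the first and third conditions exclude $o(n)$ partners. A row holds $x$ or a neighbour of $x$ in $O(\zeta n)$ exchanges. This follows from Step 4 for vertices that have not moved, and from the third condition for those that have. So $O(\zeta n)$ free pairs are used at each row, and the second condition excludes $O(\zeta n)$ partners. A choice is therefore always possible.

The retained units are now completely placed, without collisions and outside $P\cup X\cup Q$. Their pins and slots are in position. Let $H$ consist of the pairs that lie neither in these units nor in $P\cup X\cup Q$. Each row has lost $O(\theta n)$ sound edges, so $H$ has maximum degree $O(\theta n)$.

\medskip
\emph{Step 6: covering $H$.} Split $\cR$ into $\Theta(\nu n)$ lists of $h$ units. Distribute the evicted switches among them greedily, so that each list receives $o(n)$ disjoint switches that avoid its targets. This is possible because each row lies in $o(n)$ evicted switches and is a target $o(n)$ times. Form carriers by Lemma \ref{carrier}, and pin the points of their switches to their present rows.

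Likewise, distribute the edges of $H$ so that each of these carriers receives a matching of at most $\sqrt\theta\,n$ edges that avoids its targets. For a given edge, only $O(\sqrt\theta\,n)$ carriers are excluded.

Now place these carriers and the discarded units, one at a time. Put the pins on their targets. In each new carrier, put an induced matching, neither containing nor adjacent to a pin, on the edges assigned from $H$. Place at most $D$ further vertices, adjacent to no placed vertex, so that the number remaining is divisible by $D+1$.

All other edges are to occupy unused edges of $X-(P\cup Q)$. At each stage, only $O(\nu n)$ edges of $X$ at any row are unavailable. Split the remaining vertices into $D+1$ equal independent sets, and split the remaining rows at random into $D+1$ equal parts. By typicality and the codegree criterion for regularity \cite{DLR}, the available edges satisfy the hypothesis of Theorem \ref{blowup} with $d=\gamma/2$, provided that $\nu$ and $\theta$ are small. Only $O(\sqrt\theta\,n)$ vertices have placed neighbours, and each is thereby restricted to at least a fraction $\gamma^D/2$ of its part. Thus Theorem \ref{blowup} completes the placement.

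\medskip
\emph{Step 7: setting the gadgets.} Let $L$ be the unused part of $X$. Then $K_n$ is the edge-disjoint union of $Q$, the units, $P$ and $L$. Every choice of states for the gadgets yields complete placements of the original graphs $F_i$ that respect the pins.

With no adjuster flipped, \eqref{stubs} shows that the degrees in row $v$ add up to $n-1-b(v)$, where $b(v)=\deg_L(v)-2\ell$. Hence $\sum b(v)=0$, and $b(v)\equiv0\pmod g$ by \eqref{congruence}. Also $|b(v)|=O(\nu n)$.

Delete any $O(\nu n)$ edges at each row from $X$. Any two rows still have at least $\gamma^2n/2$ common neighbours. Counting paths of length two from $U$ to its complement, we see that at least $\gamma^2n|U|/8$ edges leave each set $U$ with $|U|\leq n/2$. We use this twice.

First, apply it to the edges of $X$ at which no adjuster was evicted. If $g=0$, then $b=0$ and we flip nothing. Otherwise write $g=\sum m_\delta\delta$ over the thick values. For each $\delta$, apply (F1) to $m_\delta b/g$, and flip the $\delta$-adjusters at the resulting arcs. This changes the total degree at each row $v$ by $b(v)$.

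Second, apply it to $L$, which has $\ell n$ edges. A set $U$ with $|U|\leq n/2$ has degree sum $(2\ell+O(\nu n))|U|$. It therefore spans at most $\ell|U|$ edges and meets at least $\ell|U|$ edges. So (F2) gives an orientation with all out-degrees $\ell$, and hence with in-degrees $\ell+b(v)$.

By Theorem \ref{network}, the switches can now be set so that the states decompose $P\cup L$. Thus $\cF$ decomposes $K_n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
1. Necessity is clear. Conversely, label the terms equal to $d$ in the $n$ lists with vertices of $F$ of degree $d$, using each vertex $t$ times. This defines a $t$-regular bipartite multigraph between the lists and $V(F)$. By K\"onig's theorem, it splits into $t$ perfect matchings, which are the columns of a row-sum matrix. Since $t\geq(n-1)/\Delta>K$, no graph is $K$-special, and Theorem \ref{main} applies.

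2. Let $F$ have $n_d>0$ vertices of degree $d$, for each positive degree $d$ that occurs. Write the gcd of these degrees as $g=\sum m_dd$, with $m_d=O(1)$, and let $t=\binom n2/e(F)$. Round $tn_d/n$ up or down to integers $a(v,d)$ with $\sum_va(v,d)=tn_d$. Then $\sum_dd\,a(v,d)=n-1-gz(v)$, for integers $z(v)=O(1)$ with sum zero.

Give the $v$-th list $a(v,d)+m_dz(v)$ terms equal to $d$. For large $C$ these numbers are non-negative, since $t/n\geq(n-1)/(\Delta|V(F)|)$. Their sum is at most $t/C+O(1)\leq t$. Pad the lists with zeros and apply part 1.

3. For large $C$ the statement is vacuous unless $n$ is large. Append single edges to bring the total to $\binom n2$. There are more than $K$ of them, so none is $K$-special.

Add the columns of the original graphs one at a time, always giving the largest degrees to the rows with the smallest sums. The row-sums then differ by at most $\Delta$. By $O(1)$ exchanges within columns, put all $K$-rare vertices in distinct rows. The amounts by which the row-sums fall short of $n-1$ now differ by $O(1)$, have even sum, and have mean at least $2C$. For large $C$ they are therefore the degrees of a loopless multigraph. Its edges give the remaining columns, and Theorem \ref{main} applies.
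\end{proof}

\begin{proof}[Proof of Corollary \ref{suns}]
Let $t=n(n-1)/(4k)$, and note that $n\equiv0,1\pmod4$. Round $(n-1)/4$ up or down to integers $a(v)$ with sum $tk$. Give the $v$-th list $a(v)$ terms equal to $3$ and $n-1-3a(v)$ terms equal to $1$.

If $n\equiv1\pmod4$, each list has $(n-1)/2\leq t$ terms. If $n\equiv0\pmod4$, each has at most $n/2+1$ terms. In this case $n\neq2k$, as $t$ is an integer, so $2k\leq n-2$ and hence $t>n/2$. In both cases the lists can be padded with zeros to length $t$. Part 1 of Corollary \ref{consequences}, with $\Delta=3$, gives the decomposition whenever $n$ exceeds an absolute constant.
\end{proof}

\end{document}
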